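\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\renewcommand{\S}{\mathbb S}
\renewcommand{\O}{\Omega}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\sro}{\sqrt{\rho}}

\title[The ideal gas with degenerate viscosities]{Global weak solutions to the heat-conducting Navier--Stokes equations for an ideal gas with degenerate viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global weak solutions to the full compressible Navier--Stokes--Fourier system for an ideal polytropic gas, in dimensions two and three, for large data which may contain vacuum. The viscosities are nonlinear functions of the density, vanish on the vacuum and satisfy the Bresch--Desjardins relation. No cold pressure, radiation, drag or capillarity is needed. The internal energy balance holds as an equality in the sense of distributions, and the total energy is conserved. The main step shows that limits of renormalized solutions satisfy the mechanical energy equality, which forces the viscous heating to converge strongly. A quantum term may be included, and we perform the semi-classical limit.
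\end{abstract}

\maketitle

\section{Introduction}

The basic model of a viscous, heat-conducting gas is the Navier--Stokes--Fourier system with pressure $\rho\theta$ and internal energy $c_v\theta$. The classical existence theories for large data in dimension three change this equation of state, by adding a pressure which does not come from the temperature. For barotropic flows with degenerate viscosities, such corrections were removed in \cite{VY,LX,LV,BVY}. Our purpose is to remove them for heat-conducting flows.

On the torus $\O=(\R/\mathbb Z)^d$, $d=2$ or $3$, we consider
\begin{equation}\label{sys}
\begin{split}
&\partial_t\rho+\Dv(\rho u)=0,\\
&\partial_t(\rho u)+\Dv(\rho u\otimes u)+\nabla(\rho\theta)=\Dv\S+\kappa\Dv\A(\nabla z),\\
&c_v\big(\partial_t(\rho\theta)+\Dv(\rho\theta u)\big)-\Dv(k\nabla\theta)=\S:\D u-\rho\theta\Dv u,
\end{split}
\end{equation}
with initial values $\rho_0$, $\rho_0u_0$, $\rho_0\theta_0$. Here $c_v>0$ and $\kappa\ge0$ are constants, $(\nabla u)_{ij}=\partial_ju_i$, $\D u$ is the symmetric part of $\nabla u$, and
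$$
\A(G)=\mu(\rho)G+\big(\rho\mu'(\rho)-\mu(\rho)\big)(\operatorname{tr}G)I,\qquad \S=2\A(\D u),\qquad z=\frac{\nabla\mu(\rho)}{\rho}.
$$
Thus $\S=2\mu\D u+\lambda(\Dv u)I$, with the Bresch--Desjardins relation $\lambda=2(\rho\mu'-\mu)$. The main case is $\kappa=0$, the Navier--Stokes--Fourier system itself. For $\kappa>0$, the additional term is a Korteweg force in the form found in \cite{BCNV}. When $\mu=\nu\rho$, it is the quantum force $2\kappa\nu^2\rho\nabla(\Delta\sro/\sro)$.

We assume that $\mu\in C^\infty(0,\infty)$, $\mu(0)=0$, and that for some $c>0$,
\begin{equation}\label{hmu}
\mu(\rho)\ge c\rho,\qquad \alpha_1\mu\le\rho\mu'\le\alpha_2\mu,\qquad 1-\frac1d<\alpha_1\le1\le\alpha_2<\infty .
\end{equation}
The heat conductivity is $k=k_0(\theta)+m(\rho)k_1(\theta)$. The functions $k_0,k_1\in C([0,\infty))\cap C^\infty(0,\infty)$ are bounded above and below by positive multiples of $(1+\theta)^a$, and
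\begin{equation}\label{hk}
\text{either}\quad\text{(i)}\ \ m=\mu,\ \ a>\frac{d-2}{2},\qquad\text{or}\quad\text{(ii)}\ \ m(\rho)=\rho,\ \ a>1.
\end{equation}
Examples are $\mu=\nu\rho$ with $k=(1+\rho)(1+\theta)^a$, $a>1/2$, and the model laws of \cite{BD07}, namely $\mu=\rho^{\alpha_1}+\rho^{\alpha_2}$ with $k=(1+\rho)(1+\theta^a)$, $a\ge2$.

Set $H(\rho)=\int_0^\rho\mu'(s)s^{-1/2}ds$, so that $\sro\,z=\nabla H(\rho)$, and set $Y=(u,\sqrt\kappa\,z)$. The mechanical energy, the total energy and the entropy are
$$
E_{\rm m}=\frac12\int_\O\rho|Y|^2,\qquad E=E_{\rm m}+c_v\int_\O\rho\theta,\qquad \mathcal S=\int_\O\rho(c_v\ln\theta-\ln\rho).
$$
For smooth positive densities, the continuity equation implies
\begin{equation}\label{eqz}
\partial_t(\rho z)+\Dv(\rho z\otimes u)=-\Dv\A(\nabla u^T).
\end{equation}
Hence, formally, $\partial_t(\rho Y)+\Dv(\rho Y\otimes u)=\Dv\T$, where, with $p=\rho\theta$,
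\begin{equation}\label{defT}
\T=\big(\S+\kappa\A(\nabla z)-pI,\ -\sqrt\kappa\,\A(\nabla u^T)\big).
\end{equation}
Since $\nabla z$ is symmetric, $\T:\nabla Y$ equals the heat source $Q=\S:\D u-p\Dv u$.

Weak solutions are defined in Definition \ref{defweak}. Our main result is the following.

\begin{theo}\label{main}
Assume \eqref{hmu} and \eqref{hk}. Let $\kappa\ge0$, and let $\rho_0\ge0$, $\rho_0\not\equiv0$, $\theta_0\geq0$ and $u_0$ satisfy
\begin{equation}\label{data}
H(\rho_0)\in H^1(\O),\quad \sqrt{\rho_0}\,u_0\in L^2(\O),\quad \rho_0\theta_0,\ \rho_0\ln\theta_0\in L^1(\O).
\end{equation}
There exists a weak solution of \eqref{sys} on $\R^+\times\O$ with the following properties.
\begin{enumerate}
\item For every $T>0$, there is $C_T$, independent of $\kappa\in[0,1]$, such that
$$
\operatorname*{ess\,sup}_{t\le T}\|H(\rho(t))\|_{H^1}+\int_0^T\!\!\int_\O\big(\mu|\nabla Y|^2+\rho\theta^2\big)\le C_T .
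$$
\item For almost every $t>0$, we have $E(t)=E(0)$ and
\begin{equation}\label{entropy}
\mathcal S(t)\ge\mathcal S(0)+\int_0^t\!\!\int_{\{\rho>0\}}\Big(\frac{\S:\D u}{\theta}+\frac{k|\nabla\theta|^2}{\theta^2}\Big).
\end{equation}
\item The solution is renormalized, without defect measure: for every $\vfi\in C_c^\infty(\R^{2d})$, in the sense of distributions,
\begin{equation}\label{renorm}
\partial_t(\rho\vfi(Y))+\Dv(\rho\vfi(Y)u)=\Dv(\vfi'(Y)\T)-\T:\big(\vfi''(Y)\nabla Y\big).
\end{equation}
\end{enumerate}
\end{theo}

\begin{coro}[The semi-classical limit]\label{cor}
Fix data satisfying \eqref{data}, and consider the solutions constructed in Theorem \ref{main} for a sequence $\kappa\to0$. Along a subsequence, $\rho$ converges in $C([0,T];L^1(\O))$, and $\sro\,Y$, $\sro\,\theta$, $\sqrt\mu\,\D u$ converge strongly in $L^2((0,T)\times\O)$, for every $T$. The limit is a weak solution for $\kappa=0$ with the properties (1)--(3).
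\end{coro}

Let us compare with earlier work. For nondegenerate viscosities, Feireisl \cite{F} and Feireisl and Novotn\'y \cite{FN} constructed variational solutions. In these, the balance of internal energy or of entropy is relaxed to an inequality, and the pressure laws exclude the ideal gas. Large strong solutions were recently obtained in dimension two \cite{LeiSong}, under constitutive assumptions different from ours.

For degenerate viscosities, Bresch and Desjardins used their entropy \cite{BD03} to prove the stability of weak solutions to the heat-conducting system \cite{BD07}. They take $a\geq2$ and add a cold pressure, singular at $\rho=0$, which rules out vacuum sets of positive measure. Mucha, Pokorn\'y and Zatorska \cite{MPZ} constructed solutions for $\mu=\rho$ with both a cold and a radiative pressure. The existence results \cite{VY,LX,BVY}, and \cite{AS,LV,JP} with capillarity, need no cold pressure but are barotropic.

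The closest works are two preprints of Guo and Xie on the ideal gas with degenerate viscosity. The first \cite{GX1} states the sequential stability of variational solutions. The second \cite{GX2} announces existence without cold pressure. To our knowledge, they concern a linear viscosity and a formulation by inequalities. We do not use them. What we claim as new is the existence of solutions which satisfy \emph{all three equations} of \eqref{sys} and conserve the energy, for the nonlinear viscosities \eqref{hmu}, and for conductivities down to the exponents in \eqref{hk}.

There are three difficulties. First, the source $\S:\D u$ is only bounded in $L^1$, and weak convergence yields only an inequality in the temperature equation. We start from the idea of Lacroix-Violet and Vasseur \cite{LV} of renormalizing in the velocity. We truncate $Y$ and $\ln\rho$ together at a height $j$. The remainder is then $o(1/j)$ along dyadic $j$, as in the theory of parabolic equations with $L^1$ data \cite{BM}. This is just small enough to test the truncated equation against its own solution. The limit therefore satisfies the mechanical energy \emph{equality}, so that neither kinetic energy nor dissipation is lost. The Mellet--Vasseur estimate \cite{MV} is not needed. The test is justified by the density-weighted average used in \cite{LS,NNT}. There, as in \cite{Yu}, energy equality is obtained under additional assumptions on the solution.

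Second, the work of the pressure is not controlled by the energy, and closing the Bresch--Desjardins estimate requires a bound on $\iint\rho\theta^2$. We interpolate between the total energy, the dissipation of $\sqrt{\rho\theta}$, and an estimate of Boccardo--Gallou\"et type \cite{BG}. The result is sublinear when $a>(d-2)/2$.

Third, the approximation must respect all these estimates. We apply the Galerkin method to the effective velocity $u+z$, in the spirit of \cite{J,BDZ,BVY}. This scheme has no energy identity. We recover one in the limit from the same chain rule.

The result has limitations. The viscosities depend on the density only, and the conductivity grows with the density. The hard-sphere exponent $a=1/2$ is not reached for $d=3$. Finally, $\rho|u|^3$ is not known to be integrable, so we do not obtain the local conservative form of the total energy balance. It is replaced by the internal energy equation and \eqref{renorm}.

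\section{Preliminary results and main ideas}

We write $\O_T=(0,T)\times\O$, and $L^pX$ for $L^p(0,T;X)$. The constants in $\lesssim$ and $\asymp$ are independent of the approximation parameters unless stated otherwise. By \eqref{hmu},
\begin{equation}\label{basic}
\begin{gathered}
\A(G):G\asymp\mu|G|^2,\qquad H(\rho)\asymp\mu/\sro,\qquad \rho\lesssim\mu\lesssim H(\rho)^2,\\
\rho|z|\asymp\mu|\nabla\ln\rho|,\qquad |\nabla\sro|^2\lesssim\mu|\nabla\ln\rho|^2\lesssim\rho|z|^2 .
\end{gathered}
\end{equation}

\begin{defi}
Let $\sro\in L^2H^1$, and let $y:\{\rho>0\}\to\R^l$ be measurable. A measurable function $\nabla y$ on $\{\rho>0\}$ is the \emph{gradient} of $y$ if, for every $\vfi\in C_c^\infty(\R\times\R^l)$, the function $\vfi(\ln\rho,y)$, extended by zero, lies in $L^1W^{1,1}$ and
$$
\nabla\vfi(\ln\rho,y)=\partial_1\vfi(\ln\rho,y)\,\frac{\nabla\rho}{\rho}+\partial_y\vfi(\ln\rho,y)\nabla y .
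$$
\end{defi}

The gradient is unique almost everywhere on $\{\rho>0\}$. All expressions containing $u$, $z$ or such a gradient are set to zero on the vacuum. Let $K(\theta)=\int_0^\theta k_0$.

\begin{defi}\label{defweak}
A triple $(\rho,u,\theta)$ with $\rho,\theta\ge0$ is a \emph{weak solution} of \eqref{sys} if $Y$ and $\theta$ have gradients, if for every $T$
\begin{gather*}
\rho\in C([0,T];L^1),\quad H(\rho)\in L^\infty H^1,\quad \sro\,u\in L^\infty L^2,\quad\rho\theta\in L^\infty L^1,\\
\sqrt\mu\,\nabla Y,\ \sro\,\theta\in L^2(\O_T),\qquad K(\theta),\ m(\rho)k_1(\theta)\nabla\theta\in L^1(\O_T),
\end{gather*}
and if the three equations \eqref{sys} hold, with their initial values, against test functions in $C_c^\infty([0,\infty)\times\O)$. The heat flux is understood as
$$
k\nabla\theta=\nabla K(\theta)+m(\rho)k_1(\theta)\nabla\theta .
$$
\end{defi}

As in \cite{F}, the temperature of the vacuum enters only through $K(\theta)$. Our solutions also satisfy $\nabla(\rho u)=\rho\nabla u+u\otimes\nabla\rho$, which is the relation defining the viscous stress in \cite{LV}.

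We now describe the approximation. For $0<\eps\le1$, choose a smooth function $\tau_\eps$ with $0\le\tau_\eps'\le1$, equal to the identity on $[-1/\eps,1/\eps]$ and locally constant outside $[-2/\eps,2/\eps]$. Put
$$
\mu_\eps(\rho)=\rho\,e^{-\tau_\eps(\ln\rho)}\mu\big(e^{\tau_\eps(\ln\rho)}\big),\qquad \Theta(\theta)=\frac{\theta}{1+\eps\theta},\qquad p=\rho\,\Theta(\theta).
$$
Then $\mu_\eps$ satisfies \eqref{hmu} with the same constants, and $\mu_\eps=\mu$ for $|\ln\rho|\le1/\eps$. Moreover $\mu_\eps\asymp\rho$ and $\mu_\eps'\asymp1$, with constants depending on $\eps$. \emph{For approximate solutions, $\mu$ stands for $\mu_\eps$, and $\A,\S,z,H,m,k,\T,Q$ are built from $\mu_\eps$ and this $p$.}

Let $X_N$ be the space of vector-valued trigonometric polynomials of degree at most $N$, and $P_N$ the $L^2$ projection onto it. Let $\kappa>0$ and $0<r\le1$. A \emph{Galerkin solution} is a classical solution, with $\rho,\theta>0$, $w(t)\in X_N$ and $u:=w-z$, of
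\begin{equation}\label{gal}
\begin{split}
&\partial_t\rho+\Dv(\rho w)=\Delta\mu(\rho),\\
&P_N\big[\partial_t(\rho w)+\Dv(\rho w\otimes u)+\nabla p-\Dv\A(\nabla u+\kappa\nabla z)+r\rho|w|^2w\big]=0,\\
&c_v\big(\partial_t(\rho\theta)+\Dv(\rho\theta u)\big)-\Dv(k\nabla\theta)=Q.
\end{split}
\end{equation}
The first line is the continuity equation for $(\rho,u)$, so \eqref{eqz} holds exactly. Set $Z=(Y,\ln\rho)\in\R^{2d+1}$, and complete $\T$ by a zero row. A Galerkin solution satisfies
\begin{equation}\label{eqZ}
\partial_t(\rho Z)+\Dv(\rho Z\otimes u)=\Dv\T+f,\qquad f=\big(-r\rho|w|^2w,\ 0,\ -\rho\Dv u\big),
\end{equation}
except that the first $d$ equations hold only after applying $P_N$.

Let $F=\int_\O\rho\,\Phi(Z)$, where $\Phi(Z)=\frac12|w|^2+\frac{1+\kappa}2|z|^2$. This is a combination of the mechanical energy and the Bresch--Desjardins entropy. Test the second line of \eqref{gal} with $w$, and \eqref{eqz} with $(1+\kappa)z$. The terms $\A(\nabla u):\nabla z$ cancel, and we get
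\begin{equation}\label{Fid}
\frac{dF}{dt}+\int_\O\Big(\A(\nabla u):\nabla u+\kappa\A(\nabla z):\nabla z+r\rho|w|^4\Big)=\int_\O p\Dv w .
\end{equation}

We fix some exponents. Let $s=3$ if $d=3$. If $d=2$, let $s\ge3$ be such that $a>1/(s-1)$. Choose $0<\sigma<\min(a,1/4)$, with $\sigma\le a-1$ in case (ii), so small that
\begin{equation}\label{expo}
b:=a+1-\sigma>\frac{s}{s-1}.\qquad\text{Then}\quad q:=b+\frac{s-2}{s-1}>2 .
\end{equation}
The following estimates are proved in the appendix.

\begin{prop}\label{apriori}
Consider a Galerkin solution on $[0,T]$ such that
$$
\kappa,\quad \Big|\ln\int_\O\rho_0\Big|,\quad F(0),\quad -\mathcal S(0),\quad \sup_{t\le T}\int_\O\rho\theta
$$
are all at most $M$. Then, with $C=C(T,M)$ independent of $\eps,\kappa,r,N$,
\begin{gather}
\|H(\rho)\|_{L^\infty H^1}+\|\sro\,u\|_{L^\infty L^2}+\|(1+\theta)^b\|_{L^1L^3}\le C,\label{est1}\\
\int_{\O_T}\Big(\mu|\nabla Z|^2+\frac{|\T|^2}{\mu}+\rho|Z|^2+r\rho|w|^4\Big)\le C,\label{est2}\\
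\int_{\O_T}\Big(\frac{k|\nabla\theta|^2}{\theta^{1+\sigma}}+\rho\theta^q+\mu\theta^{b+1/2}\Big)\le C.\label{est3}
\end{gather}
\end{prop}

For a smooth function $\vfi$ on $\R^{2d+1}$, the error in the renormalized form of \eqref{eqZ} is
\begin{multline*}
\mathcal R_\vfi(\psi)=\int_\O\rho_0\vfi(Z_0)\psi(0)\\
+\int_0^\infty\!\!\int_\O\Big(\rho\vfi(Z)(\partial_t\psi+u\cdot\nabla\psi)-\T:\nabla\big(\psi\vfi'(Z)\big)+\psi\vfi'(Z)\cdot f\Big).
\end{multline*}
Vector-valued $\vfi$ are treated componentwise. Fix $\chi\in C_c^\infty(\{|Z|<2\})$, equal to $1$ on $\{|Z|\le1\}$, and let
$$
\vfi_j(Z)=\chi(Z/j)\,Y,\qquad j\in\{1,2,4,8,\dots\}.
$$

\begin{defi}
An \emph{$\eps$-solution} is a global Galerkin solution with $r\le\eps$ and $N\ge1/\eps$ such that, for $T=1/\eps$,
\begin{gather}
\sup_{t\le T}\,c_v\int_\O\rho\theta\le E(0)+\eps,\qquad \int_0^T\big(E(t)-E(0)\big)_+dt\le\eps,\label{A1}\\
|\mathcal R_{\vfi_j}(\psi)|\le\eps\|\psi\|_{C^1}\qquad\text{for } j\le1/\eps,\ \ \psi\in C_c^1([0,T)\times\O).\label{A2}
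\end{gather}
\end{defi}

Theorem \ref{main} and Corollary \ref{cor} will follow from the next result.

\begin{theo}\label{second}
\begin{enumerate}
\item Let $\kappa>0$ and $0<\eps\le1$. Let $\rho_0,\theta_0$ be smooth and positive, and let $u_0+z_0$ be a trigonometric polynomial. Then there exists an $\eps$-solution with these data.
\item Consider $\eps_n$-solutions with $\eps_n\to0$ and $\kappa_n\to\kappa\ge0$. Suppose that $|\ln\rho_{0,n}|\le1/\eps_n$ and that, for some data as in Theorem \ref{main},
\begin{equation}\label{dataconv}
\begin{gathered}
H(\rho_{0,n})\to H(\rho_0)\text{ in }H^1,\qquad \sqrt{\rho_{0,n}}\,u_{0,n}\to\sqrt{\rho_0}\,u_0\text{ in }L^2,\\
\rho_{0,n}\theta_{0,n}\to\rho_0\theta_0,\quad \rho_{0,n}\ln\theta_{0,n}\to\rho_0\ln\theta_0\quad\text{in }L^1,
\end{gathered}
\end{equation}
where $H$ is built from the original $\mu$. Then a subsequence converges, in the sense of Corollary \ref{cor}, to a weak solution of \eqref{sys} with the properties (1)--(3) of Theorem \ref{main}.
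\end{enumerate}
\end{theo}

\section{From Galerkin solutions to renormalized solutions in the presence of a drag force}

In this section we prove part (1) of Theorem \ref{second}.

\subsection{Preliminary lemmas}

The first lemma is a chain rule. We write $L^p_\rho=L^p(\O_T;\rho\,dx\,dt)$.

\begin{lemm}\label{chain}
Let $\rho\in C([0,T];L^1)$ be a nonnegative, nonzero solution of $\partial_t\rho+\Dv(\rho u)=0$, and suppose that $\nabla\rho=\rho\xi$. Let $u,\xi,y,\nabla y,\Sigma\in L^2_\rho$ satisfy $\nabla(\rho y)=\rho(\nabla y+y\otimes\xi)$ and
$$
\partial_t(\rho y)+\Dv(\rho y\otimes u)=\Dv(\rho\Sigma)+\rho g+R\qquad\text{on }[0,T)\times\O,
$$
with initial value $\rho_0y_0$, $\sqrt{\rho_0}\,y_0\in L^2$. Assume one of the following:
\begin{enumerate}
\item[(a)] $|y|,|y_0|\le L$, $g=0$, and $R$ is a finite measure;
\item[(b)] $y,u,\xi\in L^4_\rho$, $g\in L^{4/3}_\rho$, and $R=0$.
\end{enumerate}
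Let $\vfi$ be smooth, with $\vfi''$ constant outside a compact set, and let $\psi\in C_c^1([0,T)\times\O)$. Then
$$
\int_\O\rho_0\vfi(y_0)\psi(0)+\int_{\O_T}\rho\Big(\vfi(y)(\partial_t\psi+u\cdot\nabla\psi)-\Sigma:\nabla\big(\psi\vfi'(y)\big)+\psi\vfi'(y)\cdot g\Big)
$$
vanishes in case (b). In case (a), its modulus is at most $\|\psi\|_\infty\|R\|\sup_{|v|\le L}|\vfi'(v)|$. Here $\nabla\vfi'(y)$ means $\vfi''(y)\nabla y$.
\end{lemm}

\begin{proof}
Let $\eta_\delta$ be the heat kernel of $\O$ at time $\delta$. The mass is conserved, so $\rho_\delta=\eta_\delta*\rho$ is bounded below by a positive constant. Set $\hat h=\eta_\delta*(\rho h)/\rho_\delta$, and consider the measure
$$
d\pi_\delta=\rho(t,x')\,\eta_\delta(x-x')\,dx'\,dx\,dt.
$$
In integrals against $\pi_\delta$, the functions $\hat h$, $\nabla\hat h$ and $\psi$ are evaluated at $(t,x)$, and all the others at $(t,x')$. Then $\hat h=\mathbf E[h]$, where $\mathbf E$ is the conditional expectation given $(t,x)$. For $1\le p<\infty$,
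\begin{equation}\label{favre}
\|h-\hat h\|_{L^p(\pi_\delta)}\to0\quad\text{as }\delta\to0,\qquad\text{for all }h\in L^p_\rho .
\end{equation}
Indeed, this norm is at most $2\|h\|_{L^p_\rho}$, and \eqref{favre} is clear for the dense class of Lipschitz functions.

We claim that
\begin{equation}\label{rey}
\big\||y-\hat y|\,(|u|+|\xi|)\big\|_{L^2(\pi_\delta)}\to0 .
\end{equation}
In case (b), this follows from \eqref{favre} and H\"older's inequality. In case (a), $y-\hat y$ is bounded and tends to zero in $\pi_\delta$-measure, while the distribution of $|u|+|\xi|$ under $\pi_\delta$ does not depend on $\delta$. This proves the claim. Differentiating $\rho_\delta\hat y=\eta_\delta*(\rho y)$ gives
$$
\nabla\hat y=\mathbf E\big[\nabla y+(y-\hat y)\otimes\xi\big].
$$
Hence $\|\nabla\hat y-\nabla y\|_{L^2(\pi_\delta)}\to0$.

The mollified equations are $\partial_t\rho_\delta+\Dv(\rho_\delta\hat u)=0$ and
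$$
\partial_t(\rho_\delta\hat y)+\Dv(\rho_\delta\hat y\otimes\hat u)=\Dv\big(\rho_\delta\mathbf E[\Sigma-(y-\hat y)\otimes u]\big)+\rho_\delta\hat g+\eta_\delta*R .
$$
All terms are smooth in $x$. In time, $\rho_\delta$ is absolutely continuous and $\rho_\delta\hat y$ has bounded variation, the initial datum being its left limit at $t=0$. We apply the chain rule for $BV$ functions of $t$ to $\rho_\delta\vfi(\hat y)$. In case (a) we have $|\hat y|\le L$, so the contribution of $R$, jumps included, is bounded by $\sup_{|v|\le L}|\vfi'(v)|\,\eta_\delta*|R|$. Therefore
\begin{multline*}
\int_\O\rho_{0,\delta}\vfi(\hat y_0)\psi(0)+\int\Big(\vfi(\hat y)(\partial_t\psi+u\cdot\nabla\psi)\\
-\big(\Sigma-(y-\hat y)\otimes u\big):\nabla\big(\psi\vfi'(\hat y)\big)+\psi\vfi'(\hat y)\cdot g\Big)d\pi_\delta
\end{multline*}
satisfies the stated bound.

Let $\delta\to0$. In both cases $\vfi(\hat y)-\vfi(y)\to0$ in $L^2(\pi_\delta)$ and $\vfi'(\hat y)-\vfi'(y)\to0$ in $L^4(\pi_\delta)$. The difference $\vfi''(\hat y)-\vfi''(y)$ is bounded and tends to zero in measure. Together with \eqref{rey} and the convergence of $\nabla\hat y$, this allows us to remove the hats. Finally $\eta_\delta*\psi\to\psi$ in $C^1$. The initial term is handled by the analogue of \eqref{favre} at $t=0$.
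\end{proof}

We will use two elementary facts. Suppose that $\rho_n\to\rho$ almost everywhere and in $L^1(\O_T)$.

\smallskip
\noindent\textbf{(V)} If $y_n\to y$ a.e. on $\{\rho>0\}$ and $\int\rho_n|y_n|^{p_1}\le C$, then $\rho_n^{1/p}y_n\to\rho^{1/p}y$ in $L^p$ for $1\le p<p_1$. This follows from Vitali's theorem on $\{\rho>0\}$ and from H\"older's inequality on $\{\rho=0\}$. The same holds with $\mu_n$ in place of $\rho_n$.

\smallskip
\noindent\textbf{(N)} Suppose that $G_n$ converges weakly in $L^2$ to a function which equals $G$ on $\{\rho>0\}$, where $G=0$ on $\{\rho=0\}$. Then $\liminf\|G_n\|_2\ge\|G\|_2$. If $\limsup\|G_n\|_2\le\|G\|_2$, then $G_n\to G$ strongly.

\smallskip
We apply (N) to the dissipation by writing $\A(G):G=|B(\rho)\sqrt\mu\,G|^2$, where $B=(\A/\mu)^{1/2}$ acts on matrices. Both $B$ and $B^{-1}$ are uniformly bounded and continuous in $\rho>0$.

\begin{lemm}\label{compact}
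Consider Galerkin solutions with $N_n\to\infty$, $\kappa_n\to\kappa$, and $\eps_n$ either constant or tending to zero. Assume that, for each $T$, Proposition \ref{apriori} applies for large $n$ with $M$ independent of $n$. Let $\mu$ and $p$ denote the limit laws. Along a subsequence, the following holds for every $T$.
\begin{enumerate}
\item $\rho_n\to\rho$ in $C([0,T];L^2)$, $\sqrt{\mu_n}\to\sqrt\mu$ in $L^2(\O_T)$, and $H(\rho)\in L^\infty H^1$.
\item $\rho_nY_n\to\rho Y$ in $L^1(\O_T)$. Almost everywhere on $\{\rho>0\}$, $Z_n\to Z=(u,\sqrt\kappa z,\ln\rho)$ and $\theta_n\to\theta$.
\item $\sqrt{\rho_n}\,\theta_n\to\sro\,\theta$ and $p_n/\sqrt{\mu_n}\to p/\sqrt\mu$ in $L^2(\O_T)$.
\item $Z$ and $\theta$ have gradients. Let $\omega_n=\sqrt{m_n}\,(1+\theta_n)^{(a-1-\sigma)/2}$, and define $\omega$ likewise. Then $\sqrt{\mu_n}\nabla Z_n$, $\T_n/\sqrt{\mu_n}$ and $\omega_n\nabla\theta_n$ converge weakly in $L^2(\O_T)$. On $\{\rho>0\}$, their limits are $\sqrt\mu\,\nabla Z$, $\T/\sqrt\mu$ and $\omega\nabla\theta$.
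\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{basic} and \eqref{est1}, $\sqrt{\rho_n}$ is bounded in $L^\infty H^1$ and $\mu_n$ in $L^\infty L^3$. So $\rho_n$ is bounded in $L^\infty W^{1,3/2}$ and $\partial_t\rho_n$ in $L^\infty W^{-1,3/2}$. The Aubin--Lions--Simon lemma \cite{Simon} gives (1), since $\mu_\eps$ and the associated $H$ converge locally uniformly on $[0,\infty)$ as $\eps\to0$.

The gradient $\nabla(\rho_nY_n)=\rho_n\nabla Y_n+2\sqrt{\rho_n}Y_n\otimes\nabla\sqrt{\rho_n}$ is bounded in $L^2L^1$. By \eqref{eqZ} and \eqref{est2}, each Fourier coefficient of $\rho_nY_n$ is bounded in $W^{1,4/3}(0,T)$ for large $n$. Since $W^{1,1}\subset L^1$ is compact, $\rho_nY_n$ is compact in $L^2L^1$. The limit vanishes on the vacuum by the bound on $\sqrt{\rho_n}Y_n$, and we call it $\rho Y$. Its second component is the weak limit of $\sqrt{\kappa_n\rho_n}\,\nabla H_n(\rho_n)$, which is $\sqrt\kappa\,\rho z$.

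Let $\ell(\theta)=\theta/(1+\theta)$. Omitting the index $n$, we have
$$
c_v\big(\partial_t(\rho\ell)+\Dv(\rho\ell u)\big)=\Dv(k\ell'\nabla\theta)-k\ell''|\nabla\theta|^2+\ell'Q .
$$
The terms $k\ell'\nabla\theta$, $k\ell''|\nabla\theta|^2$ and $\ell'Q$ are bounded in $L^1(\O_T)$. For the first one we use
$$
k\ell'|\nabla\theta|\lesssim k\theta^{-1-\sigma}|\nabla\theta|^2+(1+\mu)(1+\theta)^b.
$$
Also, $\nabla(\rho\ell)$ is bounded in $L^2L^1$. By \cite{Simon}, $\rho_n\ell(\theta_n)$ is compact in $L^1(\O_T)$. So a subsequence of $\theta_n$ converges a.e. on $\{\rho>0\}$, and the limit is finite by Fatou's lemma. This proves (2). Part (3) follows from (V), since $q>2$ and $\rho_n/\mu_n$ is bounded.

Let $G$ be a weak limit of $\sqrt{\mu_n}\nabla Z_n$. For $\vfi\in C_c^\infty(\R^{2d+1})$, the function $\vfi'(Z_n)/\sqrt{\mu_n}$ is bounded and converges almost everywhere, with limit zero on the vacuum. Passing to the limit in $\nabla\vfi(Z_n)=\vfi'(Z_n)\nabla Z_n$ shows that $Z$ has the gradient $G/\sqrt\mu$. The same argument applies to $\theta$, because $\omega_n\nabla\theta_n$ is bounded in $L^2$ by \eqref{est3}. The statement on $\T_n$ follows from \eqref{defT}, since $\A_n/\mu_n$ is bounded and converges a.e. on $\{\rho>0\}$.
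\end{proof}

If moreover $\sqrt{\rho_n}Y_n\to\sro\,Y$ in $L^2(\O_T)$, we can pass to the limit in $\nabla(\rho_nZ_n)=\rho_n\nabla Z_n+2\sqrt{\rho_n}Z_n\otimes\nabla\sqrt{\rho_n}$. In that case
\begin{equation}\label{prod}
\nabla(\rho Z)=\rho\nabla Z+Z\otimes\nabla\rho .
\end{equation}

\subsection{The Galerkin solutions}

In the rest of this section $\eps$, $\kappa>0$ and the smooth data are fixed, and constants may depend on them. Let $N$ be so large that $w_0\in X_N$.

Local existence follows from the usual fixed point argument. Take $\tilde w$ in a ball of $C^{1/2}([0,t_0];X_N)$ with $\tilde w(0)=w_0$, and solve the first and third equations of \eqref{gal} with $\tilde w$ in place of $w$. The first is uniformly parabolic. The maximum principle bounds $\rho$ above and below in terms of $\int\|\Dv\tilde w\|_\infty dt$. Since $0\le\Theta\le\theta$ and $\S:\D u\ge0$, it also bounds $\theta$ above and below by positive constants. The theory of scalar quasilinear parabolic equations \cite[Chapter V]{LSU} then gives unique classical solutions. The spatial derivatives of $\rho$ are controlled by the data and $\sup_t\|\tilde w\|_{X_N}$.

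Now define $w$ by the second equation, evaluating all terms at $\tilde w$ except $\partial_t(\rho w)$. The operator $P_N\rho P_N$ is invertible on $X_N$, and $p\le\rho/\eps$. So $w$ is Lipschitz in time, with a constant independent of $\theta$. For small $t_0$, the map $\tilde w\mapsto w$ is continuous and compact from the ball to itself, and Schauder's theorem applies. The solution can be continued as long as $w$ is bounded in $X_N$.

Since $|\int p\Dv w|\le C\|\sqrt\mu\,\nabla w\|_2$ and $\kappa>0$, identity \eqref{Fid} gives
\begin{equation}\label{rough}
\sup_{t\le T}F+\int_{\O_T}\Big(\rho|\nabla u|^2+\rho|\nabla z|^2+r\rho|w|^4\Big)\le C_T,
\end{equation}
with $C_T$ independent of $N$ and $r$. In particular, $\rho(t)$ is bounded in $L^2$ and has fixed positive mass. For such densities, $\int\rho|w|^2\ge c_N\|w\|_{X_N}^2$ on $X_N$. Otherwise, by weak compactness, some nonzero trigonometric polynomial would vanish on a set of positive measure. Hence the solution is global.

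Integrating the third equation of \eqref{gal} gives
\begin{equation}\label{heat}
c_v\int_\O\rho\theta(t)=c_v\int_\O\rho_0\theta_0+\int_0^t\!\!\int_\O Q .
\end{equation}
By \eqref{rough}, Proposition \ref{apriori} therefore applies with $M$ independent of $N$. Finally,
$$
\int_\O\rho|z|^4=\int_\O|z|^2z\cdot\nabla\mu=-\int_\O\mu\Dv(|z|^2z)\le C\int_\O\rho|z|^2|\nabla z|.
$$
Thus $\int_{\O_T}\rho|z|^4\le\Lambda_T$, with $\Lambda_T$ independent of $N$ and $r$. We now set $T=1/\eps$ and fix $r\le\eps$ such that $r\Lambda_T\le\eps^2/2$.

\subsection{Equation of renormalized solutions}

Let $N\to\infty$ and apply Lemma \ref{compact}. With $r$ fixed, $\int\rho_N|Z_N|^4$ is bounded on finite time intervals. By (V), $\rho_NZ_N\otimes u_N$, $\rho_N\Phi(Z_N)$ and $\rho_N|w_N|^2w_N$ converge in $L^1$. So the limit satisfies \eqref{eqZ} without projection, and it satisfies \eqref{prod}.

Since $\mu\asymp\rho$ and $\nabla\ln\rho=z/\mu'$, case (b) of Lemma \ref{chain} applies to $y=Z$, $\Sigma=\T/\rho$, $g=f/\rho$. For the limit, we obtain
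\begin{equation}\label{exact}
\mathcal R_\vfi=0\qquad\text{for every $\vfi$ as in Lemma \ref{chain}.}
\end{equation}

First take $\vfi=\Phi$. As $\nabla z$ is symmetric,
$$
\T:\nabla\Phi'(Z)=\A(\nabla u):\nabla u+\kappa\A(\nabla z):\nabla z-p\Dv w .
$$
So the limit satisfies \eqref{Fid} in the weak sense, with initial value $F(0)$. Test both versions of \eqref{Fid} with a nonnegative $\psi(t)$ of compact support, equal to $1$ on $[0,T]$. We know that $F_N\to F$ in $L^1_{\rm loc}$, and that $p_N\Dv w_N\rightharpoonup p\Dv w$ by Lemma \ref{compact}. Hence the sum of the three dissipation terms converges. Each of them is lower semicontinuous, so each converges. By (N),
$$
\sqrt{\mu_N}\nabla Y_N\to\sqrt\mu\,\nabla Y\qquad\text{strongly in }L^2(\O_T).
$$
By (V), $\sqrt{\mu_N}\nabla\ln\rho_N$ also converges strongly. Consequently $Q_N\to Q$ in $L^1(\O_T)$, and the coefficients of $\psi,\partial_t\psi,\nabla\psi$ in $\mathcal R_{\vfi_j}$ converge in $L^1(\O_T)$. In view of \eqref{exact}, property \eqref{A2} holds for large $N$.

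Next take $\vfi=|Y|^2/2$ in \eqref{exact}. Since $-|w|^2w\cdot u=-|w|^4+|w|^2w\cdot z\le|z|^4$, we get, for almost every $t\le T$,
$$
E_{\rm m}(t)+\int_0^t\!\!\int_\O Q\le E_{\rm m}(0)+r\Lambda_T\le E_{\rm m}(0)+\frac{\eps^2}2 .
$$
Now $E_{{\rm m},N}\to E_{\rm m}$ in $L^1(0,T)$, and $\int_0^t\!\int Q_N\to\int_0^t\!\int Q$ uniformly on $[0,T]$. With \eqref{heat}, this gives both inequalities in \eqref{A1} for large $N$. Part (1) of Theorem \ref{second} is proved.

\section{From renormalized solutions to the energy equality in the general case}

Consider a sequence as in part (2) of Theorem \ref{second}. Since $\rho\lesssim H(\rho)^2$, \eqref{dataconv} implies that $\rho_{0,n}\to\rho_0$ in $L^3$. It follows that $F_n(0)$ is bounded and that $E_{{\rm m},n}(0)$, $E_n(0)$ and $\mathcal S_n(0)$ converge. By the first inequality in \eqref{A1}, Proposition \ref{apriori} and Lemma \ref{compact} apply. Let $(\rho,u,\theta)$ be the limit. It satisfies the continuity equation.

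\begin{prop}\label{energy}
The limit satisfies \eqref{renorm} and, for almost every $t>0$,
\begin{equation}\label{mech}
E_{\rm m}(t)+\int_0^t\!\!\int_\O Q=E_{\rm m}(0).
\end{equation}
\end{prop}

\begin{proof}
Fix $T$, and let $\Gamma_{n,j}=\{(t,x)\in\O_T:\ j\le|Z_n|\le2j\}$. After extracting a subsequence, the limits
$$
A_j=\lim_{n\to\infty}\int_{\Gamma_{n,j}}\Big(\mu_n|\nabla Z_n|^2+\frac{|\T_n|^2}{\mu_n}+\rho_n|Z_n|^2\Big)
$$
exist. Each point belongs to at most two dyadic shells, so $\sum_jA_j<\infty$ by \eqref{est2}. In particular $A_j\to0$.

We have $|\vfi_j|\le C\min(j,|Y|)$ and $|\vfi_j'|\le C$. Both $\vfi_j''$ and the derivative $\partial_{2d+1}\vfi_j$ in the variable $\ln\rho$ are supported in $\{j\le|Z|\le2j\}$. On this set,
$$
|\vfi_j''|\le C/j,\qquad |\partial_{2d+1}\vfi_j|\le C\le C|Z|/j .
$$
Consider the terms of order zero in $\psi$ in $\mathcal R_{\vfi_j}$. The drag tends to zero in $L^1$, because
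$$
r_n\int_{\O_T}\rho_n|w_n|^3\le Cr_n^{1/4}\Big(r_n\int_{\O_T}\rho_n|w_n|^4\Big)^{3/4}.
$$
The other two terms are bounded in $L^1(\O_T)$ by
$$
\frac Cj\int_{\Gamma_{n,j}}\Big(|\T_n||\nabla Z_n|+\rho_n|Z_n||\Dv u_n|\Big).
$$
Along a subsequence, their sum converges to a measure $R_j$ with $\|R_j\|\le CA_j/j$.

The remaining terms of $\mathcal R_{\vfi_j}$ converge. Indeed, $\vfi_j(Z_n)$ and $\sqrt{\mu_n}\,\vfi_j'(Z_n)$ are bounded, and they converge almost everywhere to limits which vanish on the vacuum. The initial term converges by \eqref{dataconv}. By \eqref{A2}, the function $y_j=\vfi_j(Z)$ satisfies
\begin{equation}\label{trunc}
\partial_t(\rho y_j)+\Dv(\rho y_j\otimes u)=\Dv\big(\vfi_j'(Z)\T\big)+R_j,
\end{equation}
with initial value $\rho_0\vfi_j(Z_0)$.

The functions $\vfi_j(Z)$ and $\vfi_j'(Z)$ vanish unless $|\ln\rho|\le2j$, and there $\mu$ is comparable to $\rho$. Hence $\nabla y_j=\vfi_j'(Z)\nabla Z$ and $\Sigma=\vfi_j'(Z)\T/\rho$ belong to $L^2_\rho$. We also have $u,\nabla\ln\rho\in L^2_\rho$, and $\nabla(\rho y_j)=\rho\nabla y_j+y_j\otimes\nabla\rho$. So case (a) of Lemma \ref{chain} applies to \eqref{trunc}, with $L=Cj$.

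Take $\vfi(y)=|y|^2/2$ and $\psi=\psi(t)$. The error is at most $Cj\|R_j\|\le CA_j$, that is,
\begin{multline*}
\Big|\frac{\psi(0)}2\int_\O\rho_0|\vfi_j(Z_0)|^2+\int_{\O_T}\frac{\psi'}2\rho|y_j|^2\\
-\int_{\O_T}\psi\,\big(\vfi_j'(Z)\T\big):\big(\vfi_j'(Z)\nabla Z\big)\Big|\le C\|\psi\|_\infty A_j .
\end{multline*}
At every point of $\{\rho>0\}$, for large $j$, $y_j=Y$ and $\vfi_j'(Z)$ is the projection onto the first $2d$ coordinates. Since $\rho|Y|^2$ and $|\T||\nabla Z|$ are integrable, we may let $j\to\infty$ by dominated convergence. If $\kappa>0$, $\nabla z$ is symmetric as a limit of symmetric matrices. Thus $\T:\nabla Y=Q$ in all cases, and \eqref{mech} follows.

For $\vfi\in C_c^\infty(\R^{2d})$ and general $\psi$, the error is at most $CA_j/j$. The same passage to the limit gives \eqref{renorm}.
\end{proof}

\section{Stability and existence of weak solutions}

We keep the sequence of the previous section.

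\begin{lemm}\label{strong}
Along a subsequence, for every $T$,
$$
\sqrt{\rho_n}\,Y_n\to\sro\,Y,\quad\sqrt{\mu_n}\,\D u_n\to\sqrt\mu\,\D u\quad\text{in }L^2(\O_T),\qquad Q_n\to Q\quad\text{in }L^1(\O_T).
$$
\end{lemm}

\begin{proof}
By the second inequality in \eqref{A1}, along a subsequence, $\limsup(E_n(t)-E_n(0))\le0$ for almost every $t$. By \eqref{heat} and \eqref{mech}, this means
$$
\limsup_{n\to\infty}\Big(E_{{\rm m},n}(t)+\int_0^t\!\!\int_\O Q_n\Big)\le E_{\rm m}(0)=E_{\rm m}(t)+\int_0^t\!\!\int_\O Q .
$$
The integrals of $p_n\Dv u_n$ converge, by parts (3) and (4) of Lemma \ref{compact}. Fatou's lemma gives $\liminf E_{{\rm m},n}(t)\ge E_{\rm m}(t)$, and (N) gives
$$
\liminf\int_0^t\!\!\int_\O\S_n:\D u_n\ge\int_0^t\!\!\int_\O\S:\D u.
$$
So both quantities converge for almost every $t$. We conclude by (N), after integrating the bounded functions $E_{{\rm m},n}$ in time.
\end{proof}

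It remains to exclude concentration of the heat flux on the vacuum. We adapt a duality argument of Feireisl \cite{F}. The strong convergence of $Q_n$ turns it into a proof of equi-integrability.

\begin{lemm}\label{equi}
The sequence $K(\theta_n)$ is bounded and equi-integrable in $L^1(\O_T)$.
\end{lemm}

\begin{proof}
We omit the index $n$. Let $\bar\rho=\int_\O\rho$, and let $\zeta$ solve $-\Delta\zeta=1-\rho/\bar\rho$. The gradient of the Green function is $O(|x|^{1-d})$, and $\sro$ is bounded in $L^\infty H^1$. So $\zeta$ is uniformly Lipschitz in $x$, by Hardy's inequality if $d=3$ and by the bound on $\rho$ in $L^3$ if $d=2$. Adding a fixed constant to the solution with zero mean, we may assume $0\le\zeta\le C$. Moreover,
$$
\partial_t\zeta=-\Delta^{-1}\Dv(\rho u)/\bar\rho
$$
is bounded in $L^\infty L^3$, because $\rho u$ is bounded in $L^\infty L^{3/2}$. Hence $\sro\,\partial_t\zeta$ is bounded in $L^\infty L^2$.

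For $L\ge1$, let $\chi_L$ be smooth and nondecreasing, equal to $0$ on $[0,L]$ and to $1$ on $[2L,\infty)$. Put $h_L(\theta)=\int_0^\theta\chi_L$ and $K_L(\theta)=\int_0^\theta k_0\chi_L$. Multiply the temperature equation by $\chi_L(\theta)\zeta$. Discard the nonnegative terms $k\chi_L'|\nabla\theta|^2\zeta$ and $c_v\rho h_L\zeta|_{t=T}$, and use
$$
\int_\O k_0\chi_L\nabla\theta\cdot\nabla\zeta=\int_\O K_L(\theta)\,(1-\rho/\bar\rho).
$$
We obtain
\begin{multline*}
\int_{\O_T}K_L(\theta)\le C\int_\O\rho_0(\theta_0-L)_+\\
+C\int_{\O_T\cap\{\theta>L\}}\Big(|Q|+\rho K(\theta)+\rho\theta\big(|\partial_t\zeta|+|u|\big)+mk_1|\nabla\theta|\Big).
\end{multline*}

We claim that the right-hand side tends to zero when $n\to\infty$ and then $L\to\infty$. For the initial term, this follows from \eqref{dataconv}. For $Q_n$, recall that $Q_n\to Q$ in $L^1$, that $Q=0$ on the vacuum, and that $\theta_n\to\theta<\infty$ a.e. on $\{\rho>0\}$. By the Cauchy--Schwarz inequality and \eqref{est3}, the other terms are bounded by a multiple of $\varrho_L+\varrho_L^{1/2}$, where
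$$
\varrho_L=\int_{\O_T\cap\{\theta>L\}}\big(\rho\theta^2+\mu\theta^{a+1+\sigma}\big).
$$
Since $2<q$ and $a+1+\sigma<b+1/2$, \eqref{est3} shows that $\varrho_L\to0$ uniformly in $n$. The lemma follows, because $K_L(\theta)\ge(K(\theta)-K(2L))_+$.
\end{proof}

\noindent\underline{Proof of part (2) of Theorem \ref{second}.}
By Lemmas \ref{compact} and \ref{strong}, $\rho_nu_n\otimes u_n$ converges in $L^1$ and $\T_n\rightharpoonup\T$ in $L^1$. The drag tends to zero and $N_n\to\infty$. So the first $d$ equations of \eqref{eqZ} converge to the momentum equation. Identity \eqref{prod} holds as well.

By Lemma \ref{equi}, a subsequence of $K(\theta_n)$ converges weakly in $L^1$ to some $\overline K\ge0$. On $\{\rho>0\}$ we have $\overline K=K(\theta)$, by almost everywhere convergence. On the vacuum, where $\theta$ has not been defined so far, we set $\theta=K^{-1}(\overline K)$. Next, write
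$$
m_nk_1(\theta_n)\nabla\theta_n=\frac{m_nk_1(\theta_n)}{\omega_n}\;\omega_n\nabla\theta_n .
$$
The first factor is at most $C\sqrt{\mu_n}\,(1+\theta_n)^{(a+1+\sigma)/2}$. By \eqref{est3} and (V), it converges strongly in $L^2$ to a limit which vanishes on the vacuum. So the product converges weakly in $L^1$ to $mk_1(\theta)\nabla\theta$. Finally, $\rho_n\theta_n$, $\rho_n\theta_nu_n$ and $Q_n$ converge in $L^1$. Hence the third equation of \eqref{sys} holds.

Testing this equation with functions of time gives \eqref{heat} for the limit and almost every $t$. Adding \eqref{mech}, we get $E(t)=E(0)$. The bounds in part (1) of Theorem \ref{main} follow from Proposition \ref{apriori} by lower semicontinuity, and part (3) is contained in Proposition \ref{energy}.

It remains to prove \eqref{entropy}. We pass to the limit in the entropy identity \eqref{entid} of the appendix. For almost every $t$, the integrals of $\rho_n\ln\rho_n$ and $\rho_n(\ln\theta_n)_+$ converge, and $\eps_n\int\rho_n\theta_n\to0$. Fatou's lemma applies to $\rho_n(\ln\theta_n)_-$. This gives $\limsup\mathcal S_n(t)\le\mathcal S(t)$, and shows that $\theta>0$ a.e. on $\{\rho>0\}$. By Lemma \ref{strong}, Fatou's lemma also applies to $\S_n:\D u_n/\Theta_n$ along a subsequence. The sequence $\sqrt{k_n}\nabla\theta_n/\theta_n$ is bounded in $L^2$. By Egorov's theorem and part (4) of Lemma \ref{compact}, its weak limit equals $\sqrt k\,\nabla\theta/\theta$ on $\{\rho>0\}$. Then (N) gives \eqref{entropy}. \qed

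\medskip
\noindent\underline{Proof of Theorem \ref{main}.}
We only need smooth data satisfying \eqref{dataconv}. Approximate $H(\rho_0)$ in $H^1$ by smooth positive functions, and define $\rho_{0,n}$ by inverting $H$. Choose smooth $u_{0,n}$ with $\sqrt{\rho_{0,n}}u_{0,n}\to\sqrt{\rho_0}u_0$ in $L^2$. After a uniformly small change, $u_{0,n}+z_{0,n}$ is a trigonometric polynomial. For the temperature, truncate $\theta_0$ to $[1/L,L]$, mollify, and let $L\to\infty$ slowly enough.

Now choose $\eps_n\to0$ with $|\ln\rho_{0,n}|\le1/\eps_n$, and set $\kappa_n=\kappa+\eps_n$. Part (1) of Theorem \ref{second} provides $\eps_n$-solutions, and part (2) concludes. \qed

\medskip
\noindent\underline{Proof of Corollary \ref{cor}.}
Let $\kappa_i\to0$. By construction, the $i$-th solution is a strong limit of $\eps$-solutions. Pick one of them such that $\eps\le1/i$, its data are within $1/i$ of the given ones in the norms \eqref{dataconv}, and it is within $1/i$ of the $i$-th solution on $[0,i]$ in the norms of the corollary. Part (2) of Theorem \ref{second} applies to this diagonal sequence, with $\kappa=0$. \qed

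\appendix
\section{A priori estimates}

We prove Proposition \ref{apriori}. Constants depend on $T$ and $M$. Set
\begin{gather*}
I=\int_{\O_T}\rho\Theta^2,\qquad J=\int_{\O_T}\frac{k|\nabla\theta|^2}{\theta^{1+\sigma}},\\
D=\sup_{t\le T}F+J+\int_{\O_T}\Big(\mu|\nabla Y|^2+\mu\Theta|\nabla\ln\rho|^2+r\rho|w|^4\Big).
\end{gather*}
These quantities are finite, since the solution is classical. We will show that $D\le C(1+I)$ and that $I\le C(1+D)^\beta$ for some $\beta<1$.

\subsection{The entropy}
Multiplying the temperature equation by $1/\Theta=1/\theta+\eps$ gives
\begin{equation}\label{entid}
\frac d{dt}\Big(\mathcal S+\eps c_v\int_\O\rho\theta\Big)=\int_\O\Big(\frac{\S:\D u}{\Theta}+\frac{k|\nabla\theta|^2}{\theta^2}\Big).
\end{equation}
Since $\ln\theta\le\theta$, we deduce $\int_\O\rho\ln\rho\le C$. The set $\{\rho(t)\ge\bar\rho/2\}$ carries at least half of the mass $\bar\rho$. By the bound on $\rho\ln\rho$, its measure is at least $1/C$. As $\int\rho\theta\le M$, we have $\theta\le C$ on at least half of this set. Poincar\'e's inequality then gives, for $g=(1+\theta)^{b/2}$,
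\begin{equation}\label{poinc}
\int_0^T\|g\|_{H^1}^2\,dt\le C\Big(1+\int_{\O_T}|\nabla g|^2\Big)\le C(1+J).
\end{equation}

\subsection{The dissipation}
By \eqref{basic}, $p|\Dv u|\le\frac12\S:\D u+C\rho\Theta^2$. Multiplying the temperature equation by $\theta^{-\sigma}$, we get
$$
\sigma J+\int_{\O_T}\frac{\S:\D u}{\theta^\sigma}=\frac{c_v}{1-\sigma}\Big[\int_\O\rho\theta^{1-\sigma}\Big]_0^T+\int_{\O_T}\frac{p\Dv u}{\theta^\sigma}.
$$
Since $\Theta^2\theta^{-\sigma}\le1+\Theta^2$, it follows that
\begin{equation}\label{Jbound}
J\le C(1+I).
\end{equation}

The right-hand side of \eqref{Fid} is $\int p\Dv u-\int\nabla p\cdot z$. The first term is absorbed by the dissipation, up to $C\int\rho\Theta^2$. For the second,
$$
\nabla p\cdot z=\Theta\,\nabla\rho\cdot z+\rho\Theta'\nabla\theta\cdot z,\qquad \nabla\rho\cdot z\ge\alpha_1\mu|\nabla\ln\rho|^2 .
$$
Note that $0\le\Theta'\le1$ and $\Theta'^2/\Theta\le1/\theta$. In case (i), we use $\rho|z|\lesssim\mu|\nabla\ln\rho|$ and $\mu/\theta\lesssim k\theta^{-1-\sigma}$ to obtain
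$$
\rho\Theta'|\nabla\theta||z|\le\frac{\alpha_1}2\mu\Theta|\nabla\ln\rho|^2+Ck\theta^{-1-\sigma}|\nabla\theta|^2 .
$$
In case (ii), $\rho\lesssim k\theta^{-1-\sigma}$ because $1+\sigma\le a$. Hence
$$
\rho\Theta'|\nabla\theta||z|\le\rho|z|^2+Ck\theta^{-1-\sigma}|\nabla\theta|^2 .
$$
In both cases, Gronwall's lemma and \eqref{Jbound} give
\begin{equation}\label{Dbound}
D\le C(1+I).
\end{equation}

\subsection{The work of the pressure}
In both cases $\rho/\theta\lesssim k\theta^{-1-\sigma}$. Therefore
$$
|\nabla\sqrt p|^2\lesssim\rho\Theta|\nabla\ln\rho|^2+\rho|\nabla\theta|^2/\theta\lesssim\mu\Theta|\nabla\ln\rho|^2+k\theta^{-1-\sigma}|\nabla\theta|^2 .
$$
Let $W(t)=\|\sqrt p\|_{H^1}^2+\|g\|_{H^1}^2$. By \eqref{poinc}, $\int_0^TW\le C(1+D)$. Since $H^1\subset L^{2s}$,
$$
\|p\|_s\le CW,\qquad\|\theta\|_{sb}\le CW^{1/b},\qquad\|p\|_1\le M .
$$
The exponent $e=1/(b(s-1))\in(0,1)$ satisfies $1-1/(sb)=(1-e)+e/s$. By H\"older's inequality,
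$$
\int_\O\rho\Theta^2\le\int_\O p\,\theta\le\|p\|_1^{1-e}\|p\|_s^{e}\|\theta\|_{sb}\le CW^\beta,\qquad\beta=e+\frac1b=\frac{s}{b(s-1)} .
$$
By \eqref{expo}, $\beta<1$. Hence $I\le C(1+D)^\beta$, and \eqref{Dbound} yields $D\le C$.

\subsection{Consequences}
We have $\|\nabla H(\rho)\|_2^2=\int\rho|z|^2\le C$, and $H(\rho)\le C$ on the set $\{\rho\le2\bar\rho\}$, whose measure is at least $1/2$. So $H(\rho)$ is bounded in $L^\infty H^1$. With \eqref{poinc}, this gives \eqref{est1}. Estimate \eqref{est2} follows from \eqref{basic} and $p^2/\mu\lesssim\rho\Theta^2$.

Finally, let $\tau=(s-2)/(s-1)$, so that $q=b+\tau$ and $\tau+(1-\tau)/s+1/s=1$. By H\"older's inequality and $\mu\asymp\sro\,H(\rho)$,
\begin{align*}
\int_\O\rho\theta^q&\le\|\rho\theta\|_1^\tau\,\|\rho\|_s^{1-\tau}\,\|\theta^b\|_s\le CW,\\
\int_\O\mu\theta^{b+1/2}&\le C\|H(\rho)\|_6\,\|\rho\theta\|_1^{1/2}\,\|\theta^b\|_3\le CW .
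\end{align*}
Integrating in time gives \eqref{est3}. \qed

\end{document}
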